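# Khintchine's Theorem on Manifolds for Approximation by Rational Planes

Claude

*Autonomous unpublished manuscript*

**Abstract.** Points of $\mathbb R^n$ can be approximated by rational planes of any dimension $d$ between $0$ and $n-1$. On non-degenerate manifolds, Khintchine's theorem is known for the two extreme values of $d$, which give the simultaneous and the dual theory. For intermediate $d$ the available results determine only the almost sure exponent. We prove Khintchine's theorem, for convergence and for divergence, for every $d$ and every smooth non-degenerate manifold. We also prove the corresponding Jarník theorem for Hausdorff measures of dimension close to that of the manifold.

## 1 Introduction

The theorem of Kleinbock and Margulis [19] shows that typical points of a non-degenerate manifold have the same Diophantine exponents as typical points of $\mathbb R^n$. In the final section of [8], Beresnevich and Velani propose several directions beyond this. One is to approximate by rational planes of arbitrary dimension. Another is to replace exponents by criteria of Khintchine type. This paper combines the two in the homogeneous setting.

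### 1.1 Approximation by rational planes

Let $n\ge2$, $N=n+1$ and $0\le d\le n-1$. For $\mathbf x\in\mathbb R^n$ put $\tilde{\mathbf x}=(1,\mathbf x)$. A rational $d$-plane $L$ corresponds to a primitive decomposable vector $\mathbf L\in\bigwedge^{d+1}\mathbb Z^N$, and its height is $H(L)=|\mathbf L|$. Given a non-increasing $\psi:[1,\infty)\to(0,\infty)$, let
$$\mathcal W_d(\psi)=\{\mathbf x\in\mathbb R^n:\ |\tilde{\mathbf x}\wedge\mathbf L|<\psi(H(L))\ \text{ for infinitely many rational $d$-planes } L\}.$$
Locally $|\tilde{\mathbf x}\wedge\mathbf L|\asymp H(L)\operatorname{dist}(\mathbf x,L)$. The exponent $\omega_d(\mathbf x)$ of Schmidt [32] and Laurent [22] is the supremum of those $\tau$ for which $\mathbf x\in\mathcal W_d(h\mapsto h^{-\tau})$. For the metric theory in the ambient space see [20, 31].

### 1.2 The theory for manifolds

All manifolds in this paper are $C^\infty$. A submanifold $\mathcal M\subset\mathbb R^n$ is *non-degenerate at a point* if the partial derivatives of all orders of a local parameterisation span $\mathbb R^n$ there. It is *non-degenerate* if this holds almost everywhere.

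For $d=n-1$, Khintchine's theorem on such manifolds was proved in [1, 11, 4]. For $d=0$, the divergence case is due to Beresnevich [2] for analytic manifolds and to Beresnevich and Datta [5] in general. The convergence case is due to Beresnevich and Yang [9].

For intermediate $d$, it is observed in [8, §8] that $\omega_d=(d+1)/(n-d)$ almost everywhere on $\mathcal M$. Inhomogeneous exponents are treated in [15, 13]. These results rest on transference inequalities, which are too coarse to detect the convergence of a series. The arguments for $d=0$ and $d=n-1$ count lattice points in convex bodies. They do not carry over, since for $0<d<n-1$ the vector $\mathbf L$ must also satisfy the Plücker relations.

### 1.3 Statement of results

**Theorem 1.** *Let $\mathcal M\subset\mathbb R^n$ be non-degenerate and let $0\le d\le n-1$. Then almost no point or almost every point of $\mathcal M$ lies in $\mathcal W_d(\psi)$, according as*
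$$\sum_{h=1}^\infty h^d\,\psi(h)^{n-d}$$
*converges or diverges.*

For example, for almost every $x$ there are infinitely many rational lines $L\subset\mathbb R^3$ passing within $H(L)^{-2}(\log H(L))^{-1/2}$ of $(x,x^2,x^3)$. This fails if $1/2$ is replaced by any larger number.

**Theorem 2.** *There is $\eta=\eta(n)>0$ with the following property. Let $\mathcal M$ have dimension $m$ and be non-degenerate at every point, and let $m-\eta<s<m$. Then $\mathcal H^s(\mathcal W_d(\psi)\cap\mathcal M)$ is $0$ or $\infty$, according as*
$$\sum_{h=1}^\infty h^n\Big(\frac{\psi(h)}h\Big)^{s-m+n-d}\tag{1}$$
*converges or diverges.*

When $d$-planes are large enough to meet $\mathcal M$ transversally, the divergence half holds in the whole natural range.

**Theorem 3.** *If $m+d\ge n$, the divergence statement of Theorem 2 holds for all $s$ with $m+d-n<s<m$.*

Consequently, for $\mathcal M$ as in Theorem 2,
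$$\dim\{\mathbf x\in\mathcal M:\omega_d(\mathbf x)\ge\tau\}=m+d-n+\frac{n+1}{\tau+1}$$
for all $\tau\ge(d+1)/(n-d)$ sufficiently close to this value. If $m+d\ge n$, the right hand side is a lower bound for all larger $\tau$ as well.

The main tool is an equidistribution estimate for curves in the space of lattices (Theorem 4). Qualitative equidistribution for analytic curves is due to Shah [33], and a rate for $n=2$ is due to Yang [34]. The polynomial equidistribution theorems of [25, 26, 23] do not cover a root subgroup of $\mathrm{SL}_N$ with $N\ge4$, which is the case needed here. We therefore prove the required statement in §§4–5. That proof uses the shearing idea of Margulis and Ratner (see [30, 27]), which was made effective for closed orbits in [14]. It also uses a closing lemma in the spirit of [24].

## 2 A reformulation

### 2.1 Regular curves

Call a smooth map $\mathbf f:I\to\mathbb R^n$ on a compact interval a *regular curve* if $f_1(x)=x$ and the Wronskian $\det(\mathbf f',\dots,\mathbf f^{(n)})$ never vanishes. The following fibering argument goes back to Sprindzuk; compare [3].

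**Lemma 1.** *Let $\mathcal M$ be non-degenerate at every point. Outside a set of dimension at most $m-1$, it is covered by countably many charts $\mathbf f(x,y)$, $x\in\mathbb R$, $y\in\mathbb R^{m-1}$, in which all the curves $\mathbf f(\cdot,y)$ are regular after a permutation of the coordinates of $\mathbb R^n$.*

*Proof.* Let $\mathbf f$ be a parameterisation whose derivatives of order at most $l$ span $\mathbb R^n$ at $0$. Put $\gamma(\sigma)=(\sigma^{e_1},\dots,\sigma^{e_m})$ with $e_i=(l+1)^m+(l+1)^{i-1}$. Monomials of degree at most $l$ become distinct powers of $\sigma$, lower than the powers coming from all other monomials. Hence the components of $(\mathbf f\circ\gamma)'$ have linearly independent Taylor series, and the Wronskian of $\mathbf f\circ\gamma$ is not flat at $0$.

Let $\Xi(p,\sigma)$ be the Wronskian of $\sigma'\mapsto\mathbf f(p+\gamma(\sigma')-\gamma(\sigma))$ at $\sigma'=\sigma$. Taking $p=\gamma(\sigma)$ shows that $\Xi$ is not flat at the origin. So some $\partial_\sigma^j\Xi(p,0)$ is not flat at $p=0$, and its zeros near $0$ lie in countably many hypersurfaces. Through every other $p$ near $0$ there passes a curve along which $\mathbf f$ has non-zero Wronskian. Its parallel translates foliate a neighbourhood of $p$. Parameterise them by a coordinate $f_i$ with non-zero derivative. ∎

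### 2.2 Lattices

Let $G=\mathrm{SL}_N(\mathbb R)$, $\Gamma=\mathrm{SL}_N(\mathbb Z)$ and $\Omega=G/\Gamma$, with invariant probability measure $\mu$. Coordinates on $\mathbb R^N$ are indexed by $0,\dots,n$. We use a right-invariant Riemannian metric and write $\|\varphi\|=\sup|\varphi|+\operatorname{Lip}\varphi$. Put
$$g_t=\operatorname{diag}(e^{-nt/N},e^{t/N},\dots,e^{t/N}),\qquad v(\mathbf x)(q,\mathbf p)=(q,\mathbf p-q\mathbf x).$$
Let $\Delta(z)$ be the least covolume of a sublattice of rank $d+1$ in $z\in\Omega$. The function $\log\Delta$ is Lipschitz and $\mathrm{SO}(N)$-invariant. Moreover
$$\mu\{\Delta\le\varepsilon\}\asymp\varepsilon^N\qquad(0<\varepsilon\le1).\tag2$$
Indeed, in a Siegel set the simple roots $\alpha_i$ are bounded below and the Haar density is $\exp(-\sum i(N-i)\alpha_i)$. With $k=d+1$ we have
$$-N\log\Delta=\sum_i\min(i,k)\,(N-\max(i,k))\,\alpha_i+O(1).$$
The coefficient of $\alpha_i$ here is at most $i(N-i)$, with equality only for $i=k$. Integration gives (2).

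We may assume that $\psi\le1$ and $\psi\to0$. Define
$$e^{-t_j}=2^{-j}\psi(2^j),\qquad\varepsilon_j=2^je^{-(n-d)t_j/N}.$$
Then $t_{j+1}-t_j\ge\log2$. By condensation, (1) converges if and only if
$$\sum_je^{(m-s)t_j}\varepsilon_j^N\tag3$$
does. The series of Theorem 1 is the case $s=m$.

Split $v(\mathbf x)\mathbf L$ into the terms with and without $e_0$. Since $v(\mathbf x)\tilde{\mathbf x}=e_0$, we obtain for bounded $\mathbf x$
$$|g_{t_j}v(\mathbf x)\mathbf L|\asymp\varepsilon_j\max\Big\{\frac{H(L)}{2^j},\frac{|\tilde{\mathbf x}\wedge\mathbf L|}{\psi(2^j)}\Big\}.$$
This proves the following.

**Lemma 2.** *For $\mathbf x$ in a bounded set there are $C,c>0$ such that:*

*(a) if $\mathbf x\in\mathcal W_d(\psi)$, then $\Delta(g_{t_j}v(\mathbf x)\Gamma)\le C\varepsilon_j$ for infinitely many $j$;*

*(b) if $\Delta(g_{t_j}v(\mathbf x)\Gamma)\le c\varepsilon_j$ for infinitely many $j$, then $\mathbf x$ lies in $\mathcal W_d(\psi)$ or on a rational $d$-plane.*

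We shall use two standard mixing estimates. For Lipschitz $\varphi,\varphi'$ and $g\in G$, by [18, Appendix],
$$|\mu(\varphi\cdot\varphi'\circ g)-\mu(\varphi)\mu(\varphi')|\ll\|g\|^{-c}\|\varphi\|\|\varphi'\|.\tag4$$
If $\varphi,\varphi'$ are $\mathrm{SO}(N)$-invariant then, since $N\ge3$, Oh's theorem [28] gives
$$|\mu(\varphi\cdot\varphi'\circ g)-\mu(\varphi)\mu(\varphi')|\ll(\|g\|\|g^{-1}\|)^{-2/5}\|\varphi\|_2\|\varphi'\|_2.\tag5$$

## 3 A Borel–Cantelli principle for curves

Let $E$ be the matrix unit in position $(1,0)$ and let $u(\sigma)=1+\sigma E$. For a regular curve $\mathbf f$, let $b(x)\in G$ fix $q$ and $p_1$ and replace $p_i$ by $p_i-f_i'(x)p_1$ for $i\ge2$. Put
$$z_t(x)=b(x)\,g_t\,v(\mathbf f(x))\,\Gamma.$$
The factor $b(x)$ is bounded and commutes with $g_t$. So $z_{t+\tau}=g_\tau z_t$, and Lemma 2 holds with $z_{t_j}(x)$ in place of $g_{t_j}v(\mathbf x)\Gamma$. By Taylor's formula,
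$$\operatorname{dist}\big(z_t(x-\sigma e^{-t}),\,u(\sigma)z_t(x)\big)\ll(1+\sigma^2)e^{-t}.\tag6$$

**Theorem 4.** *For each $\theta\in(0,1)$ there is $c=c(n,\theta)>0$ such that, for every regular curve, every $t\ge0$ and all Lipschitz $\varphi:\Omega\to\mathbb R$ and $F:I\to\mathbb R$,*
$$\Big|\int_IF(x)\varphi(z_t(x))\,dx-\mu(\varphi)\int_IF\Big|\ll e^{-ct}\|\varphi\|\big(\sup|F|+e^{-(1-\theta)t}\operatorname{Lip}F\big).$$
*The implied constant is uniform over compact families of curves.*

We first deduce Theorems 1–3 from this. The case $s=1$ of the next statement follows the method of [20]. The use of energies for $s<1$ is related to [29].

**Proposition 1.** *There is $\eta=\eta(n)>0$ with the following property. Let $t_j\ge0$ satisfy $t_{j+1}-t_j\ge\log2$. Let $\varphi_j:\Omega\to[0,1]$ be $\mathrm{SO}(N)$-invariant and uniformly Lipschitz. Suppose that $1-\eta<s\le1$ and $\sum e^{(1-s)t_j}\mu(\varphi_j)=\infty$. Then*
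$$\{x\in I:\ z_{t_j}(x)\in\operatorname{supp}\varphi_j\ \text{ for infinitely many } j\}$$
*has full measure if $s=1$, and infinite $\mathcal H^s$-measure if $s<1$.*

*Proof.* Write
$$\phi_j(x)=\varphi_j(z_{t_j}(x)),\qquad\mu_j=\mu(\varphi_j),\qquad\kappa_j=e^{(1-s)t_j},\qquad w_j=\kappa_j\mu_j.$$
Let $K(y)=|y|^{-s}$ if $s<1$, and let $K$ be the Dirac mass at $0$ if $s=1$. Put $\langle F,F'\rangle_K=\int F'\cdot(K*F)$. Fix a Lipschitz $\chi\ge0$ supported in the interior of $I$. We claim that for $j\le k$, with $\tau=t_k-t_j$,
$$\kappa_j\kappa_k\langle\chi\phi_j,\chi\phi_k\rangle_K=w_jw_k\langle\chi,\chi\rangle_K+O\big(\sqrt{w_jw_k}\,e^{-\tau/5}+w_ke^{-ct_j}+e^{-ct_k}\big).\tag7$$
The implied constant may depend on $\chi$, $s$ and the curve.

Fix $\theta$ small compared with $c(n,1/2)$, and let $\ell=e^{-(1-\theta)t_k}$. Split $K=K'+K''$ as follows. If $\tau>\theta t_k$, take $K'=K$. Otherwise take $K'=\min(K,\ell^{-s})$ for $s<1$ and $K'=0$ for $s=1$.

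Since $\operatorname{Lip}\phi_j\ll e^{t_j}$, in each case $\chi\cdot(K'*\chi\phi_j)$ is bounded and has Lipschitz constant $O(1/\ell)$. Applying Theorem 4 at time $t_k$ and then at time $t_j$ gives
$$\langle\chi\phi_j,\chi\phi_k\rangle_{K'}=\mu_j\mu_k\langle\chi,\chi\rangle_{K'}+O(\mu_ke^{-ct_j}+e^{-ct_k}).$$

The kernel $K''$ occurs only when $\tau\le\theta t_k$, and it is supported on $|y|\le\ell$. For such $y$ put $g=g_\tau u(ye^{t_j})$. Then $\|g\|\ll e^{2\theta t_k}$ and $\|g\|\|g^{-1}\|\asymp e^\tau(1+|y|e^{t_j})^2$. By (6), and Theorem 4 with parameter $1/2$ applied to $\varphi_j\cdot\varphi_k\circ g$,
$$\int(\chi\phi_j)(x)\,(\chi\phi_k)(x-y)\,dx=\mu(\varphi_j\cdot\varphi_k\circ g)\int\chi(x)\chi(x-y)\,dx+O(e^{-ct_k}).$$
Insert (5) and integrate against $K''$. As $\int K(y)(1+|y|e^{t_j})^{-4/5}dy\ll\kappa_j^{-1}$, we get
$$\langle\chi\phi_j,\chi\phi_k\rangle_{K''}=\mu_j\mu_k\langle\chi,\chi\rangle_{K''}+O\big(\sqrt{\mu_j\mu_k}\,\kappa_j^{-1}e^{-2\tau/5}+e^{-ct_k}\big).$$
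Add the two estimates and multiply by $\kappa_j\kappa_k$. For small $\eta$ this gives (7), with a smaller $c$.

Now fix $J$. Let $\Sigma=\sum_{j=J}^{J'}w_j$ and $\chi'=\Sigma^{-1}\chi\sum_{j=J}^{J'}\kappa_j\phi_j$. The errors in (7) sum to $O(\Sigma+1)$. Hence, as $J'\to\infty$,
$$\langle\chi',\chi'\rangle_K\to\langle\chi,\chi\rangle_K.$$
Also, by Theorem 4, $\int F\chi'\to\int F\chi$ for every Lipschitz $F$.

If $s=1$ it follows that $\chi'\to\chi$ in $L^2$. So $\sum\phi_j=\infty$ almost everywhere.

If $s<1$, start with $\int\chi=1$ and repeat the passage from $\chi$ to $\chi'$, using $J=i$ at the $i$-th step. Choose $J'$ so that mass and energy change by less than $3^{-i}$. The supports are nested. A weak limit is therefore a non-zero measure of finite $s$-energy, supported on the set in question. A set carrying such a measure has infinite $\mathcal H^s$-measure [21, Theorem 8.7]. ∎

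### 3.1 Completing the proof of Theorems 1 and 2

The non-degenerate points form an open set, so by Lemma 1 it suffices to work in one chart. Take $\eta<\min\{1,c(n,1/2)\}$ as in Proposition 1, and let $m-\eta<s\le m$.

*Convergence.* Suppose that (3) converges. Let $Y_j$ be the set of parameters $(x,y)$ at which $\Delta(z_{t_j})\le C\varepsilon_j$. On any cube of side $e^{-t_j}$ meeting $Y_j$ we have $\Delta(z_{t_j})\le C'\varepsilon_j$.

Majorise the last condition by a Lipschitz function of $\log\Delta$. Then (2), Theorem 4 and Fubini's theorem show that $Y_j$ is covered by
$$O\big(e^{mt_j}(\varepsilon_j^N+e^{-c(n,1/2)t_j})\big)$$
such cubes. The $s$-th powers of their sides have finite sum over all $j$. So $\mathcal H^s(\limsup Y_j)=0$, and Lemma 2(a) applies.

*Divergence.* Suppose that (3) diverges. Put $\varepsilon_j'=\min\{c\varepsilon_j,1\}$. Let $\varphi_j$ be a uniformly Lipschitz function of $\log\Delta$, equal to $1$ where $\Delta\le\varepsilon_j'/2$ and to $0$ where $\Delta\ge\varepsilon_j'$. By (2), Proposition 1 applies to each curve of the chart, with exponent $s-m+1$. Only countably many points of a regular curve lie on rational $d$-planes, so Lemma 2(b) gives the result on each curve.

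For $s=m$ we finish by Fubini's theorem. For $s<m$ we use the slicing inequality [21, Theorem 7.7]. It states that the slices $Y_y$, $y\in\mathbb R^k$, of a set $Y\subset\mathbb R^m$ satisfy
$$\int^*\mathcal H^{s-k}(Y_y)\,dy\ll\mathcal H^s(Y).\tag8$$
Here we take $k=m-1$. ∎

### 3.2 Proof of Theorem 3

By (8) we may pass to slices of a chart that have dimension $n-d$ and are unions of its regular curves. So assume that $m=n-d$. Work in a small ball $B_0$ about a parameter $p_0$. Let $L_0\subset\mathbb R^n$ be a linear complement to the tangent space there.

Choose a non-zero Lipschitz $\varphi:\Omega\to[0,1]$ supported on lattices having a sublattice of rank $d+1$, of bounded covolume, whose span is very close to $b(p_0)(\mathbb Re_0\oplus L_0)$. Suppose that $\varphi(z_t(p))>0$. Then some rational $d$-plane of height $O(e^{mt/N})$, nearly parallel to $L_0$, passes within $O(e^{-t})$ of $\mathbf f(p)$. By transversality it meets $\mathcal M$ at a parameter within $O(e^{-t})$ of $p$. By Theorem 4, this happens for a fixed proportion of any ball in $B_0$ once $t$ is large.

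Thus the intersection points of height at most $H$, enlarged to balls of radius $\rho(H)=CH^{-N/m}$, cover a fixed proportion of any ball in $B_0$ for large $H$. The ubiquity theorem of [6] now applies. For decreasing $\Psi$ and $0<s<m$, it states that the points within $\Psi(H(L))$ of infinitely many intersection points form a set of infinite $\mathcal H^s$-measure, provided that $\sum_j\Psi(2^j)^s\rho(2^j)^{-m}=\infty$. Take $\Psi(H)=c\psi(H)/H$. ∎

## 4 Preliminaries for Theorem 4

From now on $s$ denotes a real variable. The letters $C,c,\alpha$ denote positive constants depending only on $n$, which may change from line to line.

### 4.1 Generic points

Let $\mathfrak g=\mathfrak{sl}_N(\mathbb R)$ and $\mathsf E=(\operatorname{ad}E)^2\in\operatorname{End}\mathfrak g$, so that $\mathsf E(Y)=-2\operatorname{tr}(EY)E$. Let $V$ be the span of the $G$-conjugates of $\mathsf E$. Since $\mathsf E$ is a highest weight vector, $V$ is a non-trivial irreducible representation, and it is defined over $\mathbb Q$.

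Let $\mathcal P=V^*$, and let $\mathcal P_{\mathbb Z}$ be the lattice dual to $V\cap\operatorname{End}\mathfrak g_{\mathbb Z}$. Put $A=2\dim\mathcal P$.

**Definition.** Let $D\ge2$ and $T\ge1$. A point $g\Gamma$ is *$(D,T)$-generic* if every non-zero $P\in g\mathcal P_{\mathbb Z}$ satisfies $|P|\ge1/D$ and
$$|P(\mathsf E)|\ge\big(D(1+|P|)\big)^{-A}\qquad\text{whenever }|P|\le T.$$

The condition weakens as $D$ increases or $T$ decreases. Reduction theory, applied to a highest weight vector in $\mathcal P_{\mathbb Z}$, gives such a point a representative with $\|g\|\ll D$. In particular the injectivity radius there is at least $D^{-C}$. The definition also gives the following stability property.

**(S)** Let $z$ be $(D,T)$-generic. Let $g$ be close to the identity and suppose that $g^{-1}\mathsf E$ is within $(DT)^{-C}$ of $\mathbb R\mathsf E$. Then $gz$ is $(CD,T/C)$-generic.

Let $\mathcal Z$ be the set of non-zero products $P_1\wedge\dots\wedge P_i$ with $P_j\in\mathcal P_{\mathbb Z}$ and $0<i<\dim\mathcal P$. By irreducibility, no element of $\mathcal Z$ is $G$-invariant.

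**Lemma 3.** *Let $h:B\to G$ be a polynomial map of bounded degree on a cube of bounded dimension. Suppose that $\sup_B|h(y)w|\ge Q$ for all $w\in\mathcal Z$. If $D,T\le Q^{1/(2A)}$, then $h(y)\Gamma$ is $(D,T)$-generic outside a set of relative measure $O(D^{-\alpha})$.*

*Proof.* We use quantitative non-divergence [19, Theorem 5.2] in the following form. Consider a polynomial family of lattices in which the covolume of every primitive sublattice has supremum $\gg1$. Then the parameters admitting a non-zero vector shorter than $\epsilon$ have relative measure $O(\epsilon^\alpha)$.

Let $p=\dim\mathcal P$. Let $\beta_\lambda\in\mathrm{SL}(\mathcal P)$ multiply the hyperplane $\{P(\mathsf E)=0\}$ by $\lambda^{-1}$ and its normal by $\lambda^{p-1}$. The theorem applies to $\beta_\lambda h(y)\mathcal P_{\mathbb Z}$ whenever $1\le\lambda\ll Q^{1/p}$. Taking $\lambda=1$ deals with the condition $|P|\ge1/D$.

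Suppose that the other condition fails for $P$. Choose a power of two $H\asymp1+|P|$ and put $\lambda=DH^2$. Then $|\beta_\lambda P|\ll(DH)^{-1}$. Summing $(DH)^{-\alpha}$ over $H$ completes the proof. ∎

**Lemma 4.** *For a regular curve and $D\le e^{ct}$, the point $z_t(x)$ is $(D,e^{ct})$-generic outside a set of $x$ of measure $O(D^{-\alpha})$.*

*Proof.* The linear algebra here is a variant of that in [33]. In a representation of $G$, let $\pi_+$ be the projection onto the sum of the weight spaces expanded by $g_t$. The stabiliser of the line $\mathbb Re_0$ preserves $\ker\pi_+$.

Consider the $N+1$ lines spanned by $e_0,\dots,e_n$ and $\pm e_0+e_1+\dots+e_n$, for a fixed choice of sign. Choose $h_i\in G$ sending the $i$-th line to $\mathbb Re_0$. We claim that $\pi_+h_iw=0$ for all $i$ forces $w$ to be $G$-invariant.

Indeed, take any $N$ of the lines. The torus preserving them contains $N$ conjugates of $g_t$, each contracting one of these lines. Their product is trivial and none of them expands $w$, so the torus fixes $w$. The Lie algebra of the stabiliser of $w$ thus contains the diagonal matrices, and so is spanned by them and by root spaces. The other tori show that every root space occurs. This proves the claim. By compactness, $\max_i|\pi_+h_iw|\gg|w'|$, where $w'$ is the component of $w$ complementary to the invariant vectors.

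If $w\in\mathcal Z$, then $w'$ is non-zero and rational with bounded denominator, so $|w'|\gg1$. Take $N+1$ equally spaced points $x_i$ in a short interval $J\subset I$. Since the Wronskian does not vanish, any $N$ of the vectors $(1,\mathbf f(x_i))$ have determinant $\gg|J|^C$. So an element of $G$ of norm $O(|J|^{-C})$ carries their lines to the lines above. It follows that
$$\max_i|g_tv(\mathbf f(x_i))w|\gg e^t|J|^C.$$

Cut $I$ into intervals $J$ of length about $e^{-t/(2C)}$. On each, replace $\mathbf f$ by a Taylor polynomial whose degree, depending only on $n$, is so large that $b(x)g_tv(\mathbf f(x))$ changes by a left factor $1+O(e^{-t})$. Apply Lemma 3 with $Q\asymp e^{t/2}$, and then (S). ∎

**Theorem 5.** *There is $B=B(n)$ such that, if $D\ge B$, $R\ge D^B$ and $z$ is $(D,R)$-generic, then*
$$\Big|\frac1{2R^2}\int_{-R^2}^{R^2}\varphi(u(s)z)\,ds-\mu(\varphi)\Big|\le\frac{\|\varphi\|}D.$$

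*Deduction of Theorem 4.* We may assume that $\theta$ is small and $t$ is large. Put $R=e^{\theta t/4}$ and $D=R^{1/B}$. In the integral, substitute $x-se^{-t}$ for $x$ and average over $|s|\le R^2$. The change in $F$, the effect of the endpoints and the error in (6) are all admissible. By Lemma 4, Theorem 5 applies to $z_t(x)$ outside a set of measure $O(D^{-\alpha})$. ∎

### 4.2 Unipotent boxes

Let $a(R)=\operatorname{diag}(R^{-1},R,1,\dots,1)$. Write $\mathfrak g=\mathfrak g_{-2}\oplus\dots\oplus\mathfrak g_2$, where $\operatorname{Ad}a(R)$ acts on $\mathfrak g_k$ by $R^k$. Let $X_k$ denote the components of $X\in\mathfrak g$. Then $\mathfrak g_2=\mathbb RE$, and $\mathfrak g_1\oplus\mathfrak g_2$ is a Heisenberg algebra.

For a subspace $W\subset\mathfrak g_1$ put $U_W=\exp(W\oplus\mathfrak g_2)$. Fix an orthonormal basis of $W$. Let $U_W(R)$ be the set of $\exp(w+sE)$ such that $|s|\le R^2$ and the coordinates of $w\in W$ lie in $[-R,R]$. Let $\omega_R$ be the uniform probability measure on it, and put
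$$\mathcal A_R\Phi(z)=\int\Phi(hz)\,d\omega_R(h).$$
In total variation we have
$$\|h_*\omega_R-\omega_R\|\ll r/R\quad(h\in U_W(r)),\qquad\|u(s)_*\omega_R-\omega_R\|\ll|s|/R^2.\tag9$$

**Lemma 5.** *There is $c_0>0$ with the following property. Let $z$ be $(D,T)$-generic, let $R\ge T$ and let $g_0\in G$. Suppose that $D,D',\|g_0\|\le T^{c_0}$. Then $g_0hz$ is $(D',T^{c_0})$-generic for all $h$ outside a set of $\omega_R$-measure $O(D'^{-\alpha})$.*

*Proof.* Write $z=g\Gamma$ with $\|g\|\ll D$. By Lemma 3 it suffices to show that $\sup_{|s|\le R^2}|u(s)gw|\ge T^c$ for $w\in\mathcal Z$. If $|w|$ exceeds a small fixed power of $T$, take $s=0$.

Otherwise consider the non-zero linear map $Y\mapsto Yw$ on $\mathfrak g$. One of its coordinates is $Y\mapsto\operatorname{tr}(Y'Y)$, where $Y'\in\mathfrak g$ is non-zero, rational with bounded denominator, and of size $O(|w|)$. Define $P\in\mathcal P$ by $P(\tau)=\operatorname{tr}(Y'\tau(Y'))$. Then $P((\operatorname{ad}E')^2)=-2\operatorname{tr}(Y'E')^2$ for every conjugate $E'$ of $E$. These conjugates span $\mathfrak g$, so $P\ne0$.

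A bounded multiple of $P$ lies in $\mathcal P_{\mathbb Z}$. Genericity therefore gives $|Egw|\ge(D+|w|)^{-C}$. As $Egw$ is the linear coefficient of the polynomial $u(s)gw$, the required bound follows. ∎

### 4.3 A closing lemma

We shall argue by contradiction, so from now on all objects depend on a suppressed index tending to infinity. Assertions are made for large values of the index, and we pass to subsequences freely. We write $D\prec R$ if $D\to\infty$ and $\log D/\log R\to0$. Whenever $D\prec R$ there is $M$ with $D\prec M\prec R$.

**Lemma 6.** *Let $M\prec S\prec T$, and let $\mathfrak s$ be a proper subalgebra of $\mathfrak g$ containing $E$. Let $\nu_0$ be a probability measure on $\Omega$ with $\|u(s)_*\nu_0-\nu_0\|\le|s|/T$. For $y_0\in\Omega$, let $\mathcal T$ be the set of $(M,T)$-generic points $hy_0$ with $h$ within $1/S$ of $\{e^Y:Y\in\mathfrak s,\ |Y|\le1\}$. Then $\nu_0(\mathcal T)\le S^{-c}$, uniformly in $y_0$.*

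*Proof.* Let $q=1+\dim\operatorname{End}\mathfrak g$. Take $B$ large, $c=B^{-q-1}$, and $\epsilon_i=S^{-cB^i}$ for $1\le i\le q$. The constants $C$ below do not depend on $B$. Suppose that $\nu_0(\mathcal T)>S^{-c}$.

Choose $h$ measurably on $\mathcal T$. For each $i$, divide $\mathcal T$ into $O(\epsilon_i^{-\dim G})$ cells on which $h$ varies by at most $\epsilon_i$. Let $J=\lceil\epsilon_i^{-\dim G-1}\rceil$. The points of a cell that do not return to it within $J$ iterates of $u(1/\epsilon_i)$ form a set with $J$ disjoint images. This set has measure $O(1/J)$, and the total over all cells is $O(\epsilon_i)$. Hence some $y\in\mathcal T$ satisfies, for every $i$,
$$u(s_i)y=h_iy,\qquad\epsilon_i^{-1}\le s_i\le\epsilon_i^{-C},\qquad\operatorname{dist}(h_i,1)\le\epsilon_i.$$
Here $h_i$ is within $O(1/S)$ of an element preserving $\mathfrak s$.

Write $y=g\Gamma$ with $\|g\|\ll M$. The maps $\tau_i=\operatorname{Ad}(g^{-1}h_i^{-1}u(s_i)g)$ are integral and have norm at most $\epsilon_i^{-C}$. They satisfy
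$$2s_i^{-2}\tau_i=g^{-1}\mathsf E+O(M^C\epsilon_i).$$
Some $\tau_{i+1}$ lies in the span $\mathcal L$ of $\tau_1,\dots,\tau_i$. This span is cut out by integral linear forms of size at most $\epsilon_i^{-C}$. The restriction $P$ of such a form to $V$ satisfies $|(gP)(\mathsf E)|\le M^C\epsilon_i^{B-C}$. If $B$ is large, genericity forces $P=0$. Thus $V\subset\mathcal L$.

By Cramer's rule, each unit element of $V$ is a combination of $\tau_1,\dots,\tau_i$ with coefficients at most $\epsilon_i^{-C}$. Conjugate by $g$, and recall that $u(s)$ preserves $\mathfrak s$. We find that unit elements of $V$ map unit vectors of $\mathfrak s$ to within $M^C\epsilon_i^{-C}/S=o(1)$ of $\mathfrak s$.

In the limit we obtain a non-zero proper subspace of $\mathfrak g$ invariant under $V$. Let $Y\ne0$ lie in it. Then the subspace contains every conjugate $E'$ of $E$ with $\operatorname{tr}(E'Y)\ne0$. These conjugates span $\mathfrak g$, a contradiction. ∎

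## 5 Proof of Theorem 5

Call a sequence of subspaces $W\subset\mathfrak g_1$ of constant dimension *biased* if there are $D\prec R$, $(D,R)$-generic points $z$, and functions $\varphi$ with
$$\|\varphi\|\le1,\qquad\mu(\varphi)=0,\qquad\mathcal A_R\varphi(z)\ge1/D.\tag{10}$$
If Theorem 5 fails, then $\{0\}$ is biased. Fix a biased $W$ of maximal dimension. We shall show that $W\ne\mathfrak g_1$ and then enlarge $W$, which gives a contradiction.

### 5.1 The algebra attached to $W$

Let $\pi$ be the orthogonal projection of $\mathfrak g_1$ onto $W$, and let $W^\perp$ be its kernel. Define a linear map $\Theta$ from $\mathfrak g$ to $W^\perp$-valued polynomials on $\mathfrak g_1\times\mathbb R$ by
$$(\Theta X)(w,s)=(1-\pi)\big(\operatorname{Ad}(\exp(\pi w+sE))X\big)_1.$$
Give $w$ weight $1$ and $s$ weight $2$. Then $\Theta X_k$ is homogeneous of weight $1-k$. So $\mathfrak s=\ker\Theta$ is a direct sum of subspaces $\mathfrak s_k\subset\mathfrak g_k$.

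We may assume that
$$|\Theta X|\ge D^{-1}\operatorname{dist}(X,\mathfrak s)\qquad(X\in\mathfrak g).\tag{11}$$
To see this, pass to a subsequence along which $i$ of the singular values of $\Theta$ are at least a fixed negative power of $D$, and the others are at most $1/Q$ with $D\prec Q$. The map $\Theta$ depends polynomially on $\pi$. By Łojasiewicz's inequality on the Grassmannian, there is $W'$ within $O(Q^{-c})$ of $W$ for which the rank is at most $i$. Its non-zero singular values are still at least a fixed negative power of $D$.

Choose $r$ with $D\prec r\prec\min(Q,R)$. By (9) and Lemma 5 there is a $(D^C,r)$-generic $z'$ with $\mathcal A_r\varphi(z')\ge1/(2D)$. Replacing $W$ by $W'$ changes this average by $O(r^2Q^{-c})$. After replacing $D$ by a power, we have both (10) and (11).

Let $P^-$ be the parabolic subgroup with Lie algebra $\mathfrak g_{-2}\oplus\mathfrak g_{-1}\oplus\mathfrak g_0$. Then $\mathfrak s$ is exactly the space of left-invariant vector fields tangent to the submanifold $P^-U_W$ of $G$. Hence $\mathfrak s$ is a subalgebra. It contains $E$, and $\mathfrak s_1=W$. Since $\operatorname{ad}E$ embeds $\mathfrak s_{-1}$ in $\mathfrak s_1$,
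$$\Lambda:=\sum_{k\le0}(1-k)\dim\mathfrak s_k\le\dim\mathfrak s+1.\tag{12}$$

Tangency also lets us thicken averages in the directions of $\mathfrak s$. Let $Y\in\mathfrak s$ with $|Y|\le\rho$ small, and let $h\in U_W(1)$. Then $he^Y=ph'$ with $p\in P^-$ within $O(\rho)$ of $1$ and $h'\in U_W$. The map $h\mapsto h'$ is $O(\rho)$-close to the identity in $C^1$, so it changes $\omega_1$ by $O(\rho)$ in total variation. For $S\ge1$ and $y\in\Omega$,
$$a(S)he^Yy=\tilde p\;a(S)h'y,\qquad\tilde p=a(S)\,p\,a(S)^{-1}.\tag{13}$$
Here $\tilde p$ is within $O(\rho)$ of $1$ and within $O(1/S)$ of $\exp\mathfrak g_0$.

Suppose that $W=\mathfrak g_1$, so that $\mathfrak s=\mathfrak g$. Take $D\prec S\prec R$. By (9), and Lemma 5 with $g_0=a(S)^{-1}$, some $(D^C,1)$-generic $y$ satisfies $\int\varphi(a(S)hy)\,d\omega_1\ge1/(2D)$. Choose $Y$ at random, with a smooth density on the ball of radius $\rho=D^{-C}$. Then $he^Yy$ has a density $\varrho$ on $\Omega$ with $\|\varrho\|\le D^C$. By (13), $\mu(\varrho\cdot\varphi\circ a(S))\ge1/(4D)$. This contradicts (4).

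Therefore $l:=\dim W^\perp\ge1$, and $\mathfrak s$ is proper.

### 5.2 The shearing step

Fix $M$ with $D\prec M\prec R$. Let $\Xi=\{\xi\in W^\perp:|\xi|\le D^3\}$.

**Proposition 2.** *Let $M\prec R_0$ and let $z_0$ be $(M,R_0)$-generic. Suppose that $|\Phi|\le1$, $\operatorname{Lip}\Phi\le M^{O(1)}$ and $\mathcal A_{R_0}\Phi(z_0)\ge\delta$, where $\delta\asymp1/D$. Then there are $R'$ with $M\prec R'\prec R_0$, a unit vector $e\in W^\perp$, and a random pair $(z',\lambda)$ with the following properties. Here $z'\in\Omega$, and $\lambda$ is a probability measure on the ball of radius $M^4$ in $\mathfrak g_1$.*

*(i) The point $z'$ is $(M,R')$-generic with probability $1-O(M^{-\alpha})$.*

*(ii) The function $\Phi'(x)=\int\Phi(e^wx)\,d\lambda(w)$ satisfies $\mathbb E\,\mathcal A_{R'}\Phi'(z')\ge\delta/2$.*

*(iii) $\mathbb E|\widehat\lambda(\xi)|\le M^{-\kappa}$ whenever $\xi\in\Xi$ and $|\xi\cdot e|\ge M^{-\kappa}$. The constant $\kappa\in(0,1)$ depends only on $n$.*

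*Proof.* **Step 1: thickening.** Take $M\prec S\prec R_0$, and let $\rho$ be a large fixed negative power of $M$. Let $\nu_0$ be the law of $y=a(S)^{-1}h''z_0$, where $h''$ has law $\omega_{R_0}$. Independently, let $h$ have law $\omega_1$ and let $Y$ be uniform in the $\rho$-ball of $\mathfrak s$. Let $\nu$ be the law of
$$x=a(S)he^Yy.$$

By (9), the law of the point $a(S)h'y$ in (13) is within $O(\rho)$ of the law of $h''z_0$. Hence $\nu(\Phi)\ge\delta-O(1/M)$. By Lemma 5 and (S), outside an event of probability $O(M^{-c})$, the point $y$ is $(M,R_0^{c_0})$-generic and $x$ is $(M,S^c)$-generic. Let $\nu'\le\nu$ be the measure obtained by discarding this event.

Define the boxes
$$\mathbf B(r)=\{X\in\mathfrak g:\ |X_k|\le r^{k-1}\text{ for }k\le1,\ \ |X_2|\le1\}.$$
We claim that there is $c_1=c_1(n)>0$ such that
$$\nu'(\exp\mathbf B(S/M)\,x')\le S^{-\Lambda-2c_1}\qquad\text{for all }x'\in\Omega.\tag{14}$$

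The event in question is $he^Yy\in\mathbf Cy'$. Here $y'=a(S)^{-1}x'$, and the logarithms of elements of $\mathbf C$ have size $S^{-1+o(1)}$ and $\mathfrak g_2$-component at most $S^{-2}$. Write $h=u(s)e^w$ and fix $w$, $Y$ and $y$. By the bound on the injectivity radius, two admissible values of $s$ within $M^{-C}$ of each other differ by at most $S^{-2+o(1)}$. So the admissible $s$ have measure at most $S^{-2+o(1)}$.

If an admissible $s$ exists, then $e^Yy$ lies in one of $O(S)$ balls of radius $S^{-1+o(1)}$, which depend only on $w$ and $y'$. Consider one such ball. It confines $y$ to a set of $\nu_0$-measure at most $S^{-c}$, by Lemma 6. Given $y$, it confines $Y$ to a set of probability at most $S^{-\dim\mathfrak s+o(1)}$. The total probability is at most $S^{-1-\dim\mathfrak s-c+o(1)}$, and (12) gives (14).

**Step 2: points that are biased at all scales.** Let $\theta>0$ be small in terms of $n$. Put $r_i=SM^{-i}$ for $1\le i\le I$, where $r_I\in[S^\theta,MS^\theta)$. Let $\mathcal G$ be the set of $x$ such that, for every $i\le I$, some $h_*\in U_W(2r_i)$ satisfies $\mathcal A_{r_i}\Phi(h_*x)\ge2\delta/3$. We claim that $\nu'(\mathcal G)\gg\delta$.

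Let $x_0$ have law $\nu$, and put $x_i=h_ix_{i-1}$, where the $h_i$ are independent with laws $\omega_{r_i}$. By (9), the law of $x_I$ is within $O(1/M)$ of $\nu$. Also, the martingale $Z_i=\mathbb E(\Phi(x_I)\mid x_0,h_1,\dots,h_i)$ satisfies
$$Z_{i-1}=\mathcal A_{r_i}\Phi(x_{i-1})+O(1/M).$$
It is bounded by $1$ and has mean at least $\delta-O(1/M)$. By optional stopping, it stays above $3\delta/4$ throughout with probability at least $\delta/5$. Since $x_{i-1}\in U_W(2r_i)x_I$, the claim follows.

**Step 3: choosing a scale.** Put $\mathsf m(r)=\sup_{x'}\nu'(\mathcal G\cap\exp\mathbf B(r)x')$. The box $\mathbf B(r)$ contains a ball of radius $r^{-3}$, so $\mathsf m(r_I)\ge S^{-C\theta}$. Compare this with (14). If $\theta$ is small, there is $r=r_{i+1}$, with $1\le i<I$, such that
$$\mathsf m(Mr)\le M^{-\Lambda-c_1}\mathsf m(r).$$

Restrict $\nu'|_{\mathcal G}$ to a set $\exp\mathbf B(r)x'$ of mass at least $\mathsf m(r)/2$. Choose an $(M,S^c)$-generic point $z_*$ in this set. Conjugating the Campbell–Hausdorff formula by $a(r)$ shows, for $X,X'\in C\mathbf B(r)$ with $X-X'\in\epsilon\mathbf B(r)$, that
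$$\log(e^Xe^{-X'})_k=(X-X')_k+O(\epsilon r^{k-2}).$$
This has two consequences. First, the restricted measure, once normalised, is the image under $X\mapsto e^Xz_*$ of a probability measure $\vartheta$ on $C\mathbf B(r)$. Secondly, since $M\prec r$, every Euclidean translate of $c\mathbf B(Mr)$ has $\vartheta$-measure at most $2M^{-\Lambda-c_1}$.

Divide $U_W(2Mr)$ into $\delta^{-C}$ small boxes, and keep the most popular box for the element $h_*$ in the definition of $\mathcal G$. After restricting and normalising $\vartheta$ again, there is a single $h_*\in U_W(2Mr)$ with
$$\mathcal A_{Mr}\Phi(h_*e^Xz_*)\ge3\delta/5\qquad\text{for $\vartheta$-almost all }X.\tag{15}$$
Translates of $c\mathbf B(Mr)$ now have measure at most $M^{-\Lambda-c_1+o(1)}$.

**Step 4: choosing a direction.** Put $\Pi(X)=\sum_{k\le0}(Mr)^{1-k}\Theta X_k$. This is a $W^\perp$-valued polynomial with no constant term.

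Suppose that $\Pi$ varies by at most $M^\gamma$ on a subset of $C\mathbf B(r)$. By (11), each $X_k$ with $k\le0$ then lies within $O(DM^\gamma(Mr)^{k-1})$ of a fixed translate of $\mathfrak s_k$. So the subset is covered by $M^{\Lambda+C\gamma+o(1)}$ translates of $c\mathbf B(Mr)$. For a small constant $\gamma$, its $\vartheta$-measure is therefore at most $M^{-c_1/2}$.

Let $c_2$ be much smaller than $\gamma$ and $c_1$. Choose a longest list $\xi_1,\dots,\xi_j\in\Xi$ with the following two properties:

- each $\xi_i$ is at distance at least $M^{-c_2}$ from the span of its predecessors;
- there is a set of $\vartheta$-measure at least $M^{-jc_2}$ on which every $\xi_i\cdot\Pi$ varies by at most $2M^{c_2}$.

If $j=l$, then $\Pi$ varies by at most $M^{(l+2)c_2}$ on this set, contrary to the previous paragraph. So $j<l$. Restrict $\vartheta$ to the set and normalise. Let $e\in W^\perp$ be a unit vector orthogonal to $\xi_1,\dots,\xi_j$. By maximality, for $\xi\in\Xi$ with $|\xi\cdot e|\ge M^{-c_2}$ and for every $X'$,
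$$\vartheta\{X:\ |\xi\cdot\Pi(X)-\xi\cdot\Pi(X')|\le M^{c_2}\}\le M^{-c_2}.\tag{16}$$

**Step 5: shearing.** Now let $h=h'h_*$, where $h'$ has law $\omega_{Mr}$. Put
$$w(X,h)=(\operatorname{Ad}(h)X)_1,\qquad z'=hz_*,$$
and let $\lambda$ be the image of $\vartheta$ under $w(\cdot,h)$. Note that $|w(X,h)|\ll M^3$. Take any $R'$ with $M\prec R'\prec S$. The law of $h$ has bounded density with respect to $\omega_{CMr}$, so Lemma 5 gives (i).

For (iii), rescale $h'$ to the unit cube. Then $\xi\cdot(w(X,h)-w(X',h))$ becomes a polynomial of degree at most $3$. Its non-constant part has norm comparable to $|\xi\cdot\Pi(X)-\xi\cdot\Pi(X')|$. Expand $|\widehat\lambda(\xi)|^2$ as a double integral, and apply (16) and van der Corput's bound for polynomial phases [12]. We obtain
$$\mathbb E|\widehat\lambda(\xi)|^2\ll M^{-c_2}+M^{-c_2/3}.$$
This gives (iii) with $\kappa=c_2/7$.

For (ii), write $he^Xz_*=e^Zhz_*$ with $Z=\operatorname{Ad}(h)X$. Since $M=r^{o(1)}$, we have $|\operatorname{Ad}(a(r)^{-1})Z|\le r^{-1+o(1)}$. Factor the exponential of this small element, and conjugate back by $a(r)$. This gives
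$$e^Z=e^{Z'}e^{Z''}e^{\zeta}\,e^{w(X,h)}\,u(s_0),$$
where $Z'\in\mathfrak g_{-2}\oplus\mathfrak g_{-1}$, $Z''\in\mathfrak g_0$ and $\zeta\in\mathfrak g_1$ satisfy
$$|Z'_k|\le r^{k-1+o(1)},\qquad|Z''|,|\zeta|\le r^{-1+o(1)},\qquad|s_0|\le r^{1+o(1)}.$$

Let $|s|\le r^{5/4}$. Then $|\operatorname{Ad}(u(s))Z'|\le r^{-1/2+o(1)}$. Moving $u(s)$ past $e^{Z''}$ multiplies $s$ by a factor $1+O(r^{-1+o(1)})$ that does not depend on $s$. Finally, $u(s)$ commutes with $e^\zeta$ and $e^{w(X,h)}$. Hence the averages over $|s|\le r^{5/4}$ of
$$\Phi(u(s)he^Xz_*)\qquad\text{and}\qquad\Phi(e^{w(X,h)}u(s)hz_*)$$
differ by at most $r^{-1/4+o(1)}$.

Multiplying $h$ on the left by such a $u(s)$, or by an element of $U_W(R')$, changes both its law and $w(X,h)$ by $O(r^{-1/2})$. Therefore
$$\mathbb E\,\Phi(he^Xz_*)=\mathbb E\int\Phi(e^{w(X,h)}h''z')\,d\omega_{R'}(h'')+O(r^{-1/5}).$$
The left hand side is at least $3\delta/5$ by (15). Integrating against $\vartheta$ gives (ii). ∎

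### 5.3 Enlarging $W$

Let $K_0$ be an integer with $\kappa K_0/2\ge5l+1$, and put $K=lK_0$. We apply Proposition 2 successively $K$ times, starting from (10) and always with the same $M$.

The $i$-th application supplies a radius $R_i$, a unit vector $e_i$ and a random pair. Put $\Xi_i=\{\xi\in\Xi:|\xi\cdot e_i|\ge M^{-\kappa}\}$. We select a value $(z_i,\lambda_i)$ of the pair, with corresponding function $\Phi_i$. We require that $z_i$ is $(M,R_i)$-generic, that $\mathcal A_{R_i}\Phi_i(z_i)\ge4^{-i}/D$, and that
$$\int_{\Xi\cap\bigcap_{j\in J}\Xi_j}\ \prod_{j\in J}|\widehat\lambda_j(\xi)|\,d\xi\le\operatorname{vol}(\Xi)\,M^{-\kappa|J|/2}\qquad\text{for all }J\subset\{1,\dots,i\}.\tag{17}$$
Such a value exists. The second requirement holds with probability $\gg1/D$ by (ii). The other two fail with probability $O(M^{-c})$, by (i), (iii) and Markov's inequality.

Let $\lambda$ be the projection of $\lambda_1*\dots*\lambda_K$ to $W^\perp$. For $w\in W^\perp$ put
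$$F(w)=\int\varphi(e^whz_K)\,d\omega_{R_K}(h).$$
A product $e^{w_1}\cdots e^{w_K}$ with $|w_i|\le M^4$ lies in $e^wU_W(M^5)$, where $w$ is the projection of $\sum w_i$ to $W^\perp$. Hence (9) gives $\int F\,d\lambda\gg1/D$. The same reasoning shows that $F$ has bounded Lipschitz constant on $|w|\le2M^5$.

Cut $F$ off smoothly between the radii $M^5$ and $2M^5$. Then convolve it, at scale $D^{-3}$, with a Schwartz function of integral $1$ whose Fourier transform is supported in the unit ball. The resulting function $F^\flat$ is bounded and equals $F+O(D^{-3})$ on $|w|\le M^5$. Its Fourier transform is supported in $\Xi$ and is $O(M^{5l})$.

Let $\Xi^*$ be the set of $\xi\in\Xi$ that lie in fewer than $K_0$ of the sets $\Xi_i$. By (17),
$$\int_{\Xi\setminus\Xi^*}|\widehat\lambda|\le M^{-5l-1+o(1)}.\tag{18}$$
Any $l$ elements of $\Xi^*$ all avoid some common $\Xi_i$, so their determinant is at most $M^{-\kappa+o(1)}$. The volume of the symmetric convex hull of $\Xi^*$ obeys the same bound. Hence there is a unit vector $e\in W^\perp$ with
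$$|\xi\cdot e|\le1/H\quad\text{on }\Xi^*,\qquad H=M^{\kappa/(2l)}.$$

Let $\beta$ be a real Schwartz function on $\mathbb R$ with $\widehat\beta=1$ on $[-1,1]$. By Fourier inversion and (18),
$$\int F^\flat\,d\lambda=\iint F^\flat(w+Hte)\,\beta(t)\,dt\,d\lambda(w)+O(M^{-1/2}).$$
So some $w_*\in\operatorname{supp}\lambda$ satisfies
$$\int_{|t|\le H}F(w_*+Hte)\,\beta(t)\,dt\gg1/D.$$

The left hand side is $\varsigma(\varphi)$, where $\varsigma$ is the image of $\mathbf 1_{|t|\le H}\,\beta(t)\,dt\otimes\omega_{R_K}$ under $(t,h)\mapsto e^{w_*+Hte}hz_K$. This signed measure has bounded total variation.

Put $W^+=W\oplus\mathbb Re$ and choose $R^+$ with $D\prec R^+\prec M$. The group $U_W$ is normal in the Heisenberg group. So an element of $U_{W^+}(R^+)$ shifts $t$ by $O(R^+/H)$ and multiplies $h$ on the left by an element of $U_W(M^5)$. It therefore changes $\varsigma$ by $O(M^{-c})$ in total variation.

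By Lemma 5 with $g_0=e^{w_*+Hte}$, the points that are not $(D^C,R^+)$-generic have $|\varsigma|$-measure $O(D^{-2})$. It follows that, at some $(D^C,R^+)$-generic point, the average of $\varphi$ or of $-\varphi$ over $U_{W^+}(R^+)$ is $\gg1/D$.

Thus $W^+$ is biased, contrary to the maximality of $W$. This proves Theorem 5, and with it Theorems 1–4. ∎

## 6 Final comments and open problems

**The range of $s$.** The proof gives no explicit value of $\eta$. Some restriction is necessary: the circle $x^2+y^2=3$ contains no point with $\omega_0>1$. It would be interesting to find the true range, and to decide for which manifolds the lower bound of Theorem 3 is sharp.

**Inhomogeneous approximation.** Our results are homogeneous. Inhomogeneous Khintchine theorems on manifolds are known for $d=n-1$ [7] and for $d=0$ [5]. For intermediate $d$ they are not addressed here.

**Smoothness and fractals.** Lemma 4 uses more derivatives than non-degeneracy requires. We expect Theorem 1 to hold under the minimal smoothness assumed in [19]. For self-similar measures the case $d=0$ is treated in [10], and one may ask which other friendly measures satisfy Theorem 1.
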